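# Linear Stability of Reissner–Nordström Spacetime up to Extremality: Sharp Decay of Metric Coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove decay of the metric coefficients for the linearized Einstein–Maxwell equations on every Reissner–Nordström black hole, from Schwarzschild to the extremal case $|Q|=M$ inclusive, with constants independent of the charge. Modulo a pure gauge solution and a linearized Kerr–Newman solution, the metric perturbation is $O(r^{-1}\tau^{-2})$, its first derivatives are $O(r^{-1}\tau^{-1})$, and its second derivatives are $O(r^{-1})$. The bounds hold in a frame that is regular at the event horizon. At extremality no choice of gauge improves any of these rates in $\tau$. For vacuum perturbations of Schwarzschild the argument gives $r^{-1}\tau^{-3}$, in place of the rate $\tau^{-1/2}$ of Hung–Keller–Wang.

## 1. Introduction

The Schwarzschild black hole is one endpoint of the Reissner–Nordström family, $|Q|\le M$, of static solutions of the Einstein–Maxwell equations

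$$\mathrm{Ric}_{ab}=2F_{ac}F_b{}^c-\tfrac12 g_{ab}F_{cd}F^{cd},\qquad dF=d{*F}=0. \tag{1.1}$$

At the other endpoint the red-shift vanishes and the Aretakis instability appears. This paper proves linear stability, at the level of metric coefficients, on the whole closed range.

Let $(h,\dot F)$ solve the linearization of (1.1). Two classes of solutions need not decay: the pure gauge solutions $(\mathcal L_\xi g,\mathcal L_\xi F)$ and the linearized Kerr–Newman solutions. Linear stability means that every solution decays after one solution of each class has been subtracted. Earlier work falls into three groups.

1. *Vacuum.* Dafermos–Holzegel–Rodnianski [DHR] proved linear stability of Schwarzschild. Hung–Keller–Wang [HKW] gave a proof through the Regge–Wheeler and Zerilli equations. Their rate is $\tau^{-1/2}$, for compactly supported data, and their frame degenerates at the horizon. Later results include [J, ABBM, HHV]. Nonlinear stability of subextremal Kerr is now known [Hi, Sz]. In particular, Hintz obtains the local rate $t^{-2-\epsilon}$ for general data and indicates how to reach $t^{-3}$.

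2. *Subextremal charge.* Giorgi [Gi] proved linear stability for $|Q|<M$; see also [DF, He]. Her estimates use the red-shift and degenerate as $|Q|\to M$. She suggests that a weaker form of stability might survive in the limit.

3. *Extremal charge.* Aretakis [Ar] found the horizon instability for scalar waves. It was extended to the master equations of (1.1) in [LMRT], and the tails of those equations were studied in [Se]. Apetroaie [Ap] proved decay, non-decay and growth statements for gauge-invariant quantities. He showed that an extreme curvature component generically fails to decay on the horizon.

To my knowledge, decay of the metric itself has not been proved at $|Q|=M$, nor uniformly as $|Q|\to M$. It is the linear counterpart of the stability statement conjectured in [DHRT, Conjecture IV.2].

We scale the horizon radius to $1$. The level sets $\Sigma_\tau$, defined in Section 2, join the future horizon to future null infinity. The pointwise norm $|\cdot|_k$ measures $k$ derivatives in a horizon-regular frame. Regular solutions and their gauge-invariant data norms $\mathbb D_N$ are defined in Section 3.

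**Theorem 1.** *There are constants $C,N$, independent of $Q$, with the following property. For $|Q|\le M$, every regular solution on $\{\tau\ge1,\ r\ge1\}$ decomposes as*

$$(h,\dot F)=(\mathcal L_\xi g,\mathcal L_\xi F)+(h_{KN},\dot F_{KN})+(\hat h,\hat F),$$

*where $\xi$ is smooth, $(h_{KN},\dot F_{KN})$ is a linearized Kerr–Newman solution, and*

$$|\hat h|_k\le C\,\mathbb D_N\,r^{-1}\tau^{k-2}\quad(k=0,1,2),\qquad |\hat F|_k\le C\,\mathbb D_N\,r^{-1}\tau^{k-1}\quad(k=0,1).$$

**Theorem 2.** *Let $J\ge2$, and suppose in addition that the master quantities with $\ell\le J$ vanish. Then, with $C,N$ depending only on $J$,*

$$|\hat h|_k\le C\,\mathbb D_N\,r^{-1}\tau^{k-J-1}\quad(k\le J+1),\qquad |\hat F|_k\le C\,\mathbb D_N\,r^{-1}\tau^{k-J}\quad(k\le J). \tag{1.2}$$

*If $|Q|<M$, it suffices that those with $\ell<J$ vanish, and $C$ then depends also on $Q$. In particular, every regular vacuum perturbation of Schwarzschild satisfies $|\hat h|\le C\,\mathbb D_N\,r^{-1}\tau^{-3}$.*

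**Theorem 3.** *Let $|Q|=M$. There are a regular solution, vanishing on $\Sigma_1\cap\{r\ge2\}$, and a constant $c>0$ with the following property. If $(h',\dot F')$ differs from this solution by any pure gauge and linearized Kerr–Newman solutions, then for all large $\tau$*

$$\sup_{\Sigma_\tau\cap\{r\le2\}}|h'|_k\ge c\,\tau^{k-2}\quad(k=0,1,2),\qquad \sup_{\Sigma_\tau\cap\{r\le2\}}|\dot F'|_k\ge c\,\tau^{k-1}\quad(k=0,1).$$

Thus the extremal black hole is linearly asymptotically stable in $C^1$, and stable but not asymptotically stable in $C^2$. The number $N$ is not optimized. For fixed $|Q|<M$ the rates are not claimed to be optimal; compare Price's law for gauge-invariant fields on Schwarzschild [MZ].

The proof has two parts. The first is a choice of gauge. In the Regge–Wheeler gauge the metric contains two transversal derivatives of a master quantity $\psi$, and these do not decay on an extremal horizon. We give a single explicit gauge in which the metric involves only $\psi$ and its outgoing null derivative $L\psi$. That derivative is well behaved both at the horizon and at null infinity, so no interpolation of gauges is needed. The second part is a decay theorem for $\psi$, uniform in $Q$, that treats the horizon and null infinity by the same argument.

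Several ingredients are known. The master equations are due to Moncrief [Mo]; see also [Ch, KI]. We rederive them covariantly, along the lines of [ST, MS], because we need formulas valid on the horizon. The weighted hierarchy adapts the $r^p$ method [DR] and its commuted versions [Ar, AAG]. Estimates uniform in the surface gravity were obtained for scalar fields in [AKU, Ga].

Sections 2–4 set up the problem and treat $\ell=0$. Sections 5 and 6 reconstruct the co-closed and closed solutions. Section 7 analyzes the master equation, and Sections 8 and 9 prove the theorems.

## 2. The Reissner–Nordström Spacetime

With horizon radius $1$, we have $2M=1+Q^2$ and $|Q|\le1$. In ingoing coordinates,

$$g=\tilde g+r^2\mathring\sigma,\qquad \tilde g=-f\,dv^2+2\,dv\,dr,\qquad f=1-\frac{2M}r+\frac{Q^2}{r^2}.$$

The Maxwell field is $F=Qr^{-2}\epsilon$, with $\epsilon=dv\wedge dr$. We orient the spacetime so that $G:={*F}=Q\mathring\epsilon$, where $\mathring\epsilon$ is the area form of the unit sphere.

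Capital indices refer to the quotient metric $\tilde g$, whose connection is $\nabla$ and whose d'Alembertian is $\tilde\Box$. Greek indices refer to $\mathring\sigma$. Subscripts on scalars denote covariant derivatives, so that $r^Ar_A=f$ and $r_{AB}=\frac12f'\tilde g_{AB}$. We write $(\star\theta)_A=\epsilon_{AB}\theta^B$, and a dot between one-forms denotes their symmetric product. Put

$$T=\partial_v,\qquad L=2\partial_v+f\partial_r,\qquad \omega=dr-\tfrac12f\,dv.$$

Then

$$\begin{gathered}\tilde g=2\,dv\cdot\omega,\qquad d\psi=\tfrac12(L\psi)\,dv+(\partial_r\psi)\,\omega,\qquad \tilde\Box=\partial_rL,\\ \star dv=dv,\qquad \star\omega=-\omega,\qquad \nabla_{(A}\omega_{B)}=\tfrac14f'\tilde g_{AB}.\end{gathered}\tag{2.1}$$

Fix a smooth function $\chi(r)\in[0,1]$ with $\chi=0$ for $r\le2$ and $\chi=1$ for $r\ge3$. Define

$$\tau=v-\int_1^r2\chi f^{-1}\,dr,\qquad y=\frac1r,\qquad D=y^2f=y^2(1-y)(1-Q^2y).$$

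The level sets $\Sigma_\tau$ are achronal. They are ingoing null for $r\le2$ and outgoing null for $r\ge3$. We work on $\mathcal R=\{\tau\ge1,\ r\ge1\}$.

The symbol $\partial_y$ always refers to the coordinates $(\tau,y)$, and $\partial_r$ to the coordinates $(v,r)$. Thus

$$\partial_r=-y^2\partial_y-2\chi f^{-1}T,\qquad L=2(1-\chi)T-D\partial_y. \tag{2.2}$$

Tensors are measured with the Riemannian metric $dv^2+dr^2+r^2\mathring\sigma$. The norm $|h|_k$ is the sum of the norms of all Lie derivatives of $h$ of order at most $k$ along $\partial_v$, $\partial_r$ and the rotation fields.

## 3. The Linearized Equations in a Spherically Symmetric Background

### 3.1. The mass identity

For a metric $\gamma_{AB}dx^Adx^B+R^2\mathring\sigma$, define, using the connection of $\gamma$,

$$\mathcal S_{AB}=-\frac2RR_{AB}+\Big(\frac{2\Box R}R+\frac{|\nabla R|^2-1}{R^2}+\frac{Q^2}{R^4}\Big)\gamma_{AB},\qquad \varpi=\frac R2\big(1-|\nabla R|^2\big)+\frac{Q^2}{2R}.$$

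Here $R_{AB}$ is the Hessian of $R$. In spherical symmetry with charge $Q$, the $AB$ Einstein equations are $\mathcal S=0$. On the background, $\varpi=M$. Direct calculation gives

$$\varpi_A=\tfrac12R^2(\mathcal S_{AB}-\gamma_{AB}\operatorname{tr}\mathcal S)R^B,\qquad \tfrac12R\operatorname{tr}\mathcal S=\Box R-\frac{2\varpi}{R^2}+\frac{2Q^2}{R^3}. \tag{3.1}$$

### 3.2. Spherical harmonics

Let $Y=Y^{\ell m}$ be a real normalized harmonic, and set $\lambda=\ell(\ell+1)$ and $\nu=\lambda-2$. Define

$$X_\alpha=\mathring\epsilon_\alpha{}^\beta Y_\beta,\qquad \hat Y=\mathring\nabla^2Y+\tfrac\lambda2Y\mathring\sigma,\qquad \hat X_{\alpha\beta}=\mathring\nabla_\alpha X_\beta+\mathring\nabla_\beta X_\alpha.$$

Then $dX=\lambda Y\mathring\epsilon$, and $\hat X=\hat Y=0$ for $\ell=1$.

Each mode with $\ell\ge1$ splits into two solutions. In the *closed* (even-parity) one, $h$ is built from $Y,dY,\hat Y$. In the *co-closed* (odd-parity) one, $h$ is built from $X,\hat X$. The linearizations $\dot F$ and $\dot G$ are closed two-forms. Therefore $\dot F=d(aX)$ in the co-closed case and $\dot G=d(bX)$ in the closed case, for functions $a,b$ on the quotient.

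### 3.3. The master equation

For $\ell\ge1$, let $s$ be a root of

$$\nu s^2-6Ms-4Q^2=0. \tag{3.2}$$

One root lies in $[-\frac23,0]$, since a nonpositive root satisfies $6M|s|\le4Q^2$. For $\ell\ge2$ there is a second root, in $(0,2]$, since the left side of (3.2) is nonnegative at $s=2$.

For each root choose $e=(e_1,e_2)$ with

$$se_2=Qe_1,\qquad (\nu s-6M)e_1=4Qe_2,\qquad \nu e_1^2+4e_2^2=1. \tag{3.3}$$

Then $|e_1|,|e_2|\le\frac12$. For $\ell\ge2$ the two vectors $e$ are linearly independent, being eigenvectors of $\begin{pmatrix}6M&4Q\\ \nu Q&0\end{pmatrix}$ with the distinct eigenvalues $\nu s$.

Set $\rho=(1+sy)^{-1}\in[\frac13,3]$, and define

$$\begin{aligned}W^-&=\lambda-\nu sy+4Q^2y^2=\rho(\lambda+sD_y),\\ W^+&=\lambda\rho+r^2\rho^{-1}\tilde\Box\rho=\rho(\lambda-sD_y+2s^2\rho D).\end{aligned}\tag{3.4}$$

Sections 5 and 6 attach to each parity, each $(\ell,m)$ with $\ell\ge1$, and each root $s$, a gauge-invariant *master quantity* $\psi$. It satisfies

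$$r^2\tilde\Box\psi=W\psi, \tag{3.5}$$

with $W=W^-$ in the co-closed case and $W=W^+$ in the closed case.

A solution is *regular* if it is smooth on $\mathcal R$ and each $\psi|_{\Sigma_1}$ is smooth up to $y=0$. The metric $r^{-2}\tilde g$ extends smoothly to $y=0$. By the characteristic initial value problem for (3.5), each $\psi$ is then smooth on $[1,\infty)\times[0,1]$. Define

$$\|\psi\|_N=\ell^N\sum_{i+n\le N}\sup_{\Sigma_1}|\partial_y^iT^n\psi|,\qquad \mathbb D_N=\sum_\psi\|\psi\|_N,$$

where the last sum runs over all master quantities.

Solutions with compactly supported Cauchy data, as in [HKW], are included after a time translation. Their master quantities vanish on $\Sigma_1$ for large $r$, and all their norms $\mathbb D_N$ are finite.

## 4. Linearized Kerr–Newman Solutions and Pure Gauge Solutions

The linearized Kerr–Newman solutions, with a magnetic charge $\dot P$ allowed, are spanned by

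$$h=\Big(\frac{2\dot M}r-\frac{2Q\dot Q}{r^2}\Big)dv^2,\qquad \dot F=\dot Qr^{-2}\epsilon+\dot P\mathring\epsilon, \tag{4.1}$$

$$h=2\Big(\frac{2M}r-\frac{Q^2}{r^2}\Big)dv\cdot X^{1m},\qquad \dot F=d\big(Qr^{-1}X^{1m}\big). \tag{4.2}$$

The closed co-vector $\xi=\xi_AY\,dx^A+\xi_2\,dY$ generates

$$\begin{aligned}\mathcal L_\xi g={}&2\nabla_{(A}\xi_{B)}Y\,dx^Adx^B+2\big(\xi_A+r^2\nabla_A(r^{-2}\xi_2)\big)dx^A\cdot dY\\&+2\xi_2\hat Y+(2rr^A\xi_A-\lambda\xi_2)Y\mathring\sigma,\end{aligned}\tag{4.3}$$

and changes $b$ by $-Qr^{-2}\xi_2$. The co-closed co-vector $\xi=\underline\xi X$ generates

$$\mathcal L_\xi g=2r^2d(r^{-2}\underline\xi)\cdot X+\underline\xi\hat X,\qquad \mathcal L_\xi F=0. \tag{4.4}$$

**Proposition 4.** *A solution with $\ell=0$ is the sum of a pure gauge solution and a solution (4.1).*

*Proof.* Choose $\xi^r$ to remove the angular part of $h$. Choose $\xi^v$, by integrating in $r$ from the horizon, to remove $h_{rr}$. The metric is then the linearization of $-e^{2\alpha}f_1dv^2+2e^\alpha dv\,dr+r^2\mathring\sigma$.

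The $rr$ equation gives $\partial_r\dot\alpha=0$, so a vector field $\xi^v(v)\partial_v$ removes $\dot\alpha$. Maxwell's equations make both charges constant. The first identity in (3.1), applied with the perturbed charge, makes the perturbed mass constant. This is (4.1). ∎

## 5. The Co-closed Solution

**Proposition 5.** *Modulo pure gauge solutions and (4.2), every co-closed mode is a sum, over the roots $s$, of terms*

$$\hat h=e_1\big[\,2(rL\psi\,dv-2\psi\,\omega)\cdot X+r\psi\hat X\,\big],\qquad \hat F=-e_2\,d(\psi X), \tag{5.1}$$

*where $\psi$ solves (3.5) with $W=W^-$. Conversely, for $\ell\ge2$, every such $\psi$ gives a solution.*

*Proof.* By (4.4) we may assume that $h=2\mathfrak h\cdot X$, with $\mathfrak h$ a one-form on the quotient. Define $\Pi$ by $d(r^{-2}\mathfrak h)=r^{-4}\Pi\,\epsilon$.

The linearized Ricci tensor of a spherically symmetric background is given in [HKW, §3.2, §6.1]. With it, the $A\alpha$ Einstein equation and the Maxwell equation become

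$$\nu\,\mathfrak h=-\star d(\Pi+4Qa),\qquad r^2\tilde\Box a=\lambda a-Qr^{-2}\Pi. \tag{5.2}$$

The only other equation is $\nabla^A\mathfrak h_A=0$, for $\ell\ge2$, and it follows from (5.2).

For any function $\Phi$, the one-form $\mathfrak h=\star d(r\Phi)$ has

$$\Pi=-r^4\nabla^A\big(r^{-2}\nabla_A(r\Phi)\big)=-r^3\tilde\Box\Phi+r(2f-rf')\Phi. \tag{5.3}$$

*The case $\ell\ge2$.* Define $\Phi$ by $\Pi+4Qa=-\nu r\Phi$. Then (5.2) is equivalent to $\mathfrak h=\star d(r\Phi)$ together with

$$\begin{aligned}r^2\tilde\Box\Phi&=(\lambda-6My+4Q^2y^2)\Phi+4Qy\,a,\\ r^2\tilde\Box a&=(\lambda+4Q^2y^2)a+\nu Qy\,\Phi.\end{aligned}\tag{5.4}$$

Write $(\Phi,a)=\sum_s(e_1,-e_2)\psi_s$. By (3.3), the system (5.4) is equivalent to (3.5) for each $\psi_s$.

*The case $\ell=1$.* Now $\Pi+4Qa$ is constant. It equals $6M$ for (4.2), so we may subtract a multiple of (4.2) and assume that it vanishes. Then $\psi=-a/e_2$ solves (3.5), and $\Phi=e_1\psi$ satisfies (5.4). By (5.3), the form $r^{-2}(\mathfrak h-\star d(r\Phi))$ is closed. It is therefore exact, and (4.4) removes it.

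In both cases, finally add (4.4) with $\underline\xi=r\Phi$. By (2.1),

$$\star d(r\Phi)+r^2d(\Phi/r)=rL\Phi\,dv-2\Phi\,\omega,$$

which gives (5.1). ∎

## 6. The Closed Solution

**Proposition 6.** *Modulo pure gauge solutions, every closed mode with $\ell\ge1$ is a sum, over the roots $s$, of terms*

$$\begin{aligned}\hat h=e_1\Big\{&\Big[\rho L\psi\,(f\,dv^2-\tilde g)+\psi\big((1-\rho)f'-W/r\big)\tilde g-4\rho'\psi\,dr\cdot\omega\Big]Y\\&-4\rho\psi\,\omega\cdot dY+2r\psi\hat Y\Big\},\qquad\qquad \hat G=e_2\,d(\psi X),\end{aligned}\tag{6.1}$$

*where $\psi$ solves (3.5) with $W=W^+$, and primes denote $d/dr$.*

The proof occupies the rest of this section.

### 6.1. The equations in the Regge–Wheeler gauge

By (4.3) we may assume that $h=k_{AB}Y\,dx^Adx^B+r^2KY\mathring\sigma$. To first order the perturbed metric is $\gamma+R^2\mathring\sigma$, with $\gamma=\tilde g+kY$ and $R=r(1+\frac12KY)$.

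The right side of the Einstein equation in (1.1) can be computed from $G$. Its $AB$ components are $-R^{-4}(Q+\lambda bY)^2\gamma_{AB}$, its $A\alpha$ components are $-2Qr^{-2}b_AY_\alpha$, and its angular part is pure trace. For $\ell\ge2$, the traceless angular equation therefore gives $\operatorname{tr}k=0$.

For $\ell=1$ there is the residual gauge freedom

$$\xi_2=r^2\phi,\qquad \xi_A=-r^2\phi_A. \tag{6.2}$$

It changes $\operatorname{tr}k$ by $-2\nabla^A(r^2\phi_A)$. Solving this wave equation for $\phi$, we again arrange $\operatorname{tr}k=0$.

The $A\alpha$ and $AB$ Einstein equations and the Maxwell equation now read

$$\nabla^Bk_{AB}-K_A=-4Qr^{-2}b_A, \tag{6.3}$$

$$\dot{\mathcal S}_{AB}=-\frac\lambda{2r^2}k_{AB}+\Big(\frac{\lambda K}{2r^2}-\frac{2\lambda Qb}{r^4}\Big)\tilde g_{AB}, \tag{6.4}$$

$$r^2\tilde\Box b=\lambda b-QK. \tag{6.5}$$

Here $\dot{\mathcal S}$ and $\dot\varpi$ are the linearizations of $\mathcal S$ and $\varpi$ in the direction $(k,\frac12rK)$. In (6.4), $\dot{\mathcal S}$ collects the terms already present in spherical symmetry. The terms containing $k$ and $K$ on the right come from the angular Laplacian in [HKW, §3.2].

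### 6.2. Decoupling

From the definition of $\varpi$,

$$\dot\varpi=\tfrac r4(rf'-2f)K+\tfrac r2\big(k_{AB}r^Ar^B-rr^AK_A\big). \tag{6.6}$$

The first identity in (3.1), together with (6.4), gives

$$\dot\varpi_A=-\tfrac\lambda4(k_{AB}r^B+Kr_A)+\lambda Qr^{-2}b\,r_A.$$

Hence $\zeta:=-\frac4\lambda\dot\varpi-rK-4Qb/r$ satisfies

$$\zeta_A=k_{AB}r^B-rK_A-4Qb_A/r. \tag{6.7}$$

Set $H=\lambda+rf'-2f=\nu+6M/r-4Q^2/r^2$, which is positive for $r\ge1$. Substituting (6.7) in (6.6), we obtain

$$rHK=-\lambda\zeta-2rr^A\zeta_A-4Q\big(\lambda b/r+2r^Ab_A\big). \tag{6.8}$$

The divergence of (6.7), simplified by (6.3), is

$$\tilde\Box\zeta=-r\tilde\Box K-4Qr^{-1}\tilde\Box b.$$

By (6.3), the linearization of $\Box R$ is $\frac r2\tilde\Box K+\frac12f'K+4Qr^{-2}r^Ab_A$. The second identity in (3.1) and the trace of (6.4) therefore give

$$r\tilde\Box K=H'K-8Qr^{-2}r^Ab_A-\lambda r^{-2}\zeta-8\lambda Qr^{-3}b.$$

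Combining these two equations with (6.5) and (6.8) yields

$$\nabla^A(r^2\zeta_A)=\big(-r^2H'-rH+4Q^2/r\big)K=-\nu rK. \tag{6.9}$$

For $\ell=1$, the transformation (6.2) changes $(K,b)$ by $(-2rr^A\phi_A-2\phi,\,-Q\phi)$. Its quotient part does not change $\dot\varpi$, because $\varpi$ is constant on the background. Its angular part changes $\dot\varpi$ by $-\frac r2(rf'-2f)\phi+r^2r^A\phi_A$. Altogether, $\zeta$ changes by $6M\phi$. By (6.9), the choice $\phi=-\zeta/6M$ preserves $\operatorname{tr}k=0$. So for $\ell=1$ we may assume that $\zeta=0$.

For every $\ell\ge1$ we can now write, uniquely,

$$(\zeta,b)=\sum_s(-\nu e_1,e_2)\,z_s.$$

By (3.2), $r^2H=(r+s)(\nu r+6M-\nu s)$. Thus (6.8) and (3.3) give

$$K=\sum_se_1K_s,\qquad K_s=\rho\big(\lambda z_s/r+2r^A\nabla_Az_s\big).$$

Since $r(1-\rho)=s\rho$, we have

$$\nabla^A(r^2\nabla_Az_s)-rK_s=r^2\tilde\Box z_s-\lambda z_s+sK_s=r^2\tilde\Box z_s+2s\rho\,r^A\nabla_Az_s-\lambda\rho z_s=:\mathcal P_s.$$

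Equation (6.9) says that $\nu\sum e_1\mathcal P_s=0$, and (6.5) says that $\sum e_2\mathcal P_s=0$. Hence each $\mathcal P_s$ vanishes. As $\rho'/\rho=s\rho/r^2$, this is (3.5) for $\psi=\rho z_s$.

### 6.3. Reconstruction and the choice of gauge

By linearity, consider one root $s$. Put $n=\rho'/\rho=(1-\rho)/r$, so that

$$n'=n^2-2n/r,\qquad W/r^2=\lambda\rho/r^2+(fn)'+fn^2. \tag{6.10}$$

We claim that

$$\begin{aligned}K&=e_1\big[2r^A\psi_A+(\lambda/r-2fn)\psi\big],\\ k_{AB}&=e_1\big[2r\psi_{AB}+4\rho\,r_{(A}\psi_{B)}-(W\psi/r+2\rho\,r^C\psi_C)\tilde g_{AB}\big].\end{aligned}\tag{6.11}$$

The first line is the formula for $K_s$. For the second, note that

$$\zeta_A+4Qb_A/r=-e_1H(\psi_A-n\psi r_A).$$

Insert this and the formula for $K$ in (6.7). The result is

$$k_{AB}r^B=e_1\Big[2rr^B\psi_{AB}+2f\rho\,\psi_A+\big(Hn-\lambda/r-2r(fn)'\big)\psi\,r_A\Big].$$

By (6.10), the last coefficient equals $-W/r$. So both sides of the second line of (6.11) have the same contraction with $r^B$, and both are traceless. In two dimensions, a symmetric traceless tensor is determined by its contraction with a non-null vector. This proves (6.11) for $r>1$, and by continuity on the horizon.

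Now add the pure gauge solution (4.3) with

$$\xi_2=e_1r\psi,\qquad \xi_A\,dx^A=e_1\big[-r\,d\psi+\psi\,(dr-2\rho\,\omega)\big].$$

The function $b=e_2\psi/\rho$ becomes $e_2\psi$, by (3.3). The angular trace of $h$ cancels, and the mixed part becomes $-4e_1\rho\psi\,\omega\cdot dY$. By (2.1), the quotient part is $e_1Y$ times

$$2\rho f\,dv\cdot d\psi-(W\psi/r+2\rho\,r^C\psi_C)\tilde g+\psi\big[(1-\rho)f'\tilde g-4\rho'\,dr\cdot\omega\big].$$

Finally, use $2r^C\psi_C=L\psi+f\partial_r\psi$ and the expression for $d\psi$ in (2.1). The terms containing $\partial_r\psi$ cancel, and (6.1) follows. ∎

## 7. Analysis of the Master Equation

Put $\beta=1-2\chi$. In the coordinates $(\tau,y)$, equation (3.5) is

$$-\frac{1-\beta^2}DT^2\psi-2\beta T\psi_y-\beta_yT\psi+(D\psi_y)_y=W\psi. \tag{7.1}$$

The interval $0\le y\le1$ has two *ends*. At null infinity put $\sigma=y$ and $\kappa=0$. At the horizon put $\sigma=1-y$ and $\kappa=1-Q^2$. For $\sigma\le\frac16$, with primes denoting $\partial_\sigma$, equation (7.1) takes the same form at both ends:

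$$2T\psi'+(D\psi')'=W\psi. \tag{7.2}$$

In this range $D\asymp\sigma(\kappa+\sigma)$ and $D'\asymp\kappa+\sigma$. Consequently, with absolute constants,

$$\sigma\le C\sqrt D,\qquad \sqrt D\le CD',\qquad |D''-2|\le CD'. \tag{7.3}$$

### 7.1. The potentials

**Lemma 7.** *Let $W=W^\pm$ and $V=DW$. The following hold with constants independent of $Q$ and $\ell$.*

*(a) $W\asymp\lambda$ and $|\partial_y^iW|\le C_i\lambda$.*

*(b) $\partial_y^2\log V\le-\frac13$ on $(0,1)$.*

*(c) At each end,*

$$|W-j(j+1)|\le C\lambda D', \tag{7.4}$$

*where $j=\ell$ at null infinity. At the horizon, $j=\ell+1$ if $s\le0$, and $j=\ell-1$ if $s>0$.*

*If $|Q|<1$, then (7.4) also holds at the horizon with $j=\ell+1$ for both roots, with $C$ depending on $Q$.*

*Proof.* In the proofs of (a) and (b), primes denote $\partial_y$. The function $D$ is affine in $Q^2$. Checking $Q^2=0$ and $Q^2=1$ gives

$$-1\le D'\le\tfrac13,\qquad |D'''|\le12,\qquad D'''\le12(2y-1)_+.$$

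Recall that either $-\frac23\le s\le0$ and $\lambda\ge2$, or $0<s\le2$ and $\lambda\ge6$. Part (a) now follows from (3.4), which also gives $W^-\ge\frac43$.

For (b), we use

$$-(\log D)''\ge\frac2{y^2}+\frac1{(1-y)^2},\qquad \frac1{y^2}+\frac1{(1-y)^2}\ge8.$$

Since $(\log W^-)''\le8Q^2/W^-\le6$, the claim holds for $W^-$.

Write $W^+=\rho Z$, with $Z=\lambda-sD'+2s^2\rho D$. Then $(\log W^+)''\le s^2\rho^2+Z''/Z$. The function $p=(1-y)(1-Q^2y)$ is nonincreasing, so

$$(\rho D)''=2\rho^3p+2y\rho(1+\rho)p'+2Q^2y^2\rho\le2\rho^3(1-y)+2\rho y^2.$$

If $s>0$, then $\rho\le1$, $s\rho\le1/y$, $Z\ge\frac{16}3$ and $Z''\le24+16$. Hence $(\log V)''\le-8+\frac{15}2$.

If $s\le0$, then $Z\ge\frac43$, $(1-y)\rho\le1$ and $s^2\rho\le\frac43$. Hence

$$(\log W^+)''\le4s^2\rho^2+6(2y-1)_++4y^2.$$

Moreover,

$$4s^2\rho^2\le\frac4{(\frac32-y)^2}\le\frac2{1-y}\le2+\frac1{2(1-y)^2}.$$

Therefore

$$(\log V)''\le\big[2+6(2y-1)_++4y^2\big]-\Big[\frac2{y^2}+\frac1{2(1-y)^2}\Big].$$

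The second bracket is at least $(2^{1/3}+2^{-1/3})^3\ge8.5$ everywhere. For $y\le\frac45$ the first bracket is at most $8.16$. For $y\ge\frac45$ the first is at most $12$ and the second is at least $14.5$. This proves (b).

For (c), note that $W=\lambda$ at $y=0$. When $Q^2=1$, the roots of (3.2) are $-2/(\ell+2)$ and $2/(\ell-1)$, and at $y=1$ we have $W=\lambda/(1+s)=j(j+1)$. Differentiating (3.2) gives

$$\frac{ds}{d(Q^2)}=\frac{3s+4}{2\nu s-6M},\qquad |2\nu s-6M|\ge3.$$

So $s$ is uniformly Lipschitz in $Q^2$, and $|W-j(j+1)|\le C\lambda(\kappa+\sigma)$. The last assertion holds because $D'\ge c\kappa>0$ near a nondegenerate horizon. ∎

The goal of this section is the following estimate.

**Theorem 8.** *Let $J\ge1$, and suppose that (7.4) holds at each end with an integer $j$ satisfying $J\le j\le\ell+1$. There are $C,N$, depending only on $J$ and the constant in (7.4), such that every smooth solution of (7.1) satisfies*

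$$|\partial_y^i\psi|\le C\|\psi\|_N\,\tau^{i-J-1}\quad(0\le i\le J+1),\qquad y(1-y)|\partial_y\psi|\le C\|\psi\|_N\,\tau^{-J-1}.$$

In the proof, $A\lesssim B$ means $A\le C\ell^NB$. We write $A=O(B)$ for $|A|\le C\|\psi\|_N^dB$, where $d\in\{1,2\}$ is the homogeneity of $A$ in $\psi$. The integer $N$ may increase finitely many times. Since $T\psi$ is again a solution, an estimate proved for all solutions also applies to $T^n\psi$.

We use a small parameter $\delta=c\,\ell^{-N_0}$. Whenever a term is absorbed by taking $\delta$ small, the constant multiplying that term is independent of $\delta$.

### 7.2. The degenerate energy and the Morawetz multiplier

Define

$$E[\psi](\tau)=\int_0^1\Big(\frac{1-\beta^2}D(T\psi)^2+D\psi_y^2+W\psi^2\Big)dy,\qquad B[\psi](\tau)=\int_\delta^{1-\delta}(\psi^2+\psi_y^2)\,dy.$$

Multiplying (7.1) by $T\psi$ gives

$$\frac{dE}{d\tau}=-2(T\psi)^2\big|_{y=0}-2(T\psi)^2\big|_{y=1}. \tag{7.5}$$

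Solving (7.1) repeatedly for $\psi_{yy}$, and applying the Sobolev inequality, we also have

$$\sup_{\delta\le y\le1-\delta}|\partial_y^i\psi|^2\lesssim\sum_{n\le i+1}B[T^n\psi]\lesssim\sum_{n\le i+1}E[T^n\psi]\qquad(i\le J+1). \tag{7.6}$$

**Lemma 9.** $\displaystyle\int_\tau^\infty B[\psi]\,d\tau'\lesssim E[\psi](\tau)+E[T\psi](\tau)$.

*Proof.* By Lemma 7, $V$ has a unique maximum $y_0$. Since $V(y_0)\ge V(\frac12)$ and $W\asymp\lambda$, the value $D(y_0)$ is bounded below.

Let $x$ be the tortoise coordinate, $dx=-dy/D$, normalized to vanish at $y_0$, and let $t=v-x$. The equation is $\psi_{tt}-\psi_{xx}+V\psi=0$. By Lemma 7(b), $-xV_x\ge0$ everywhere, and $-xV_x\ge c$ for $1\le|x|\le2$.

Let $w=(1+\varepsilon|x|)^{-1}$ and $\Psi=w\psi$. Let $\phi$ be an odd function, smooth for $x>0$, with $|\phi|\le1$, $\phi=1$ on $(0,1]$ and $\phi=0$ on $[2,\infty)$. Multiply the equation by $2xw\psi_x+w^2\psi$. Using $(xw)_x=w^2$ and $ww_{xx}-w_x^2=\varepsilon^2w^4$, we find for $x\ne0$

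$$\partial_tP^t+\partial_xP^x+\mathcal B=0,$$

where

$$\begin{aligned}P^t&=\psi_t(2xw\psi_x+w^2\psi),\\ P^x&=-xw(\psi_t^2+\psi_x^2-V\psi^2)-w^2\psi\psi_x+\varepsilon(w\operatorname{sgn}x-\phi)\Psi^2,\\ \mathcal B&=2\Psi_x^2+2\varepsilon\phi\Psi\Psi_x+(\varepsilon^2w^2+\varepsilon\phi_x)\Psi^2-xwV_x\psi^2.\end{aligned}$$

The current $P^x$ is continuous at $x=0$, so no boundary term arises there.

Fix an absolute $\varepsilon>0$ so small that $w^2\ge\frac56$ for $|x|\le2$ and the last term of $\mathcal B$ dominates $\varepsilon|\phi_x|\Psi^2$. Since $|2\varepsilon\phi\Psi\Psi_x|\le\frac32\Psi_x^2+\frac23\varepsilon^2\phi^2\Psi^2$, we get

$$\mathcal B\ge\tfrac12\Psi_x^2+\tfrac15\varepsilon^2w^2\Psi^2.$$

Integrate between two level sets of $\tau$. Put $q=\psi_x-\beta\psi_t=-D\psi_y$, the derivative along $\Sigma_\tau$. Then

$$E=\int\big((1-\beta^2)\psi_t^2+q^2+V\psi^2\big)dx.$$

The flux density through $\Sigma_\tau$ is $P^t+\beta P^x$. We have

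$$\begin{aligned}2\psi_t\psi_x-\beta(\psi_t^2+\psi_x^2)&=(1-\beta^2)(\beta\psi_t^2+2q\psi_t)-\beta q^2,\\ \psi_t-\beta\psi_x&=(1-\beta^2)\psi_t-\beta q.\end{aligned}$$

These identities and Hardy's inequality $\int w^2\psi^2dx\le C\int(q^2+V\psi^2)\,dx$ bound the flux by $CE$.

As $x\to\pm\infty$, we have $P^x\to\mp2\varepsilon^{-1}(T\psi)^2$, which is controlled by (7.5). Hence

$$\iint(w^2\psi_x^2+w^4\psi^2)\,dx\,d\tau'\le CE(\tau).$$

On $[\delta,1-\delta]$ we have $|x|\le C/\delta$ and $D\ge c\delta^2$. Since $D\psi_y=\beta T\psi-\psi_x$, applying the estimate to both $\psi$ and $T\psi$ proves the lemma. ∎

### 7.3. A hierarchy at each end

Fix an end. Write $\psi_i=\partial_\sigma^i\psi$, and set

$$Z_k=2T+D\partial_\sigma+(k+1)D',\qquad w_k=j(j+1)-k(k+1),\qquad j_*=\min(j,J+1).$$

The symbol $\mathcal E_k$ denotes any term satisfying $|\mathcal E_k|\lesssim D'\sum_{i\le k}|\psi_i|$.

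Differentiate (7.2) $k$ times. The coefficient of $\psi_k$ on the right is $W-\binom{k+1}2D''$. Using (7.3) and (7.4), and freezing the lower coefficients at $\sigma=0$, we obtain

$$Z_k\psi_{k+1}=w_k\psi_k+\sum_{i<k}c_{ki}\psi_i+\mathcal E_k,$$

with constants $|c_{ki}|\lesssim1$.

Let $k\le j_*$. For $i<k$ we have $w_i\ge2$, and $(Z_k-Z_i)\psi_{i+1}$ is of type $\mathcal E_k$. We can therefore eliminate $\psi_{k-1},\dots,\psi_0$ in turn, as in [Ar]. This gives constants $|a_{ki}|\lesssim1$ such that

$$\Theta_k=\psi_{k+1}+\sum_{i=1}^ka_{ki}\psi_i\qquad\text{satisfies}\qquad Z_k\Theta_k=w_k\psi_k+\mathcal E_k,\quad w_k\ge0. \tag{7.7}$$

In what follows, integrals in $\sigma$ run over $[0,\delta]$. Define

$$I_0=\int(D\psi_1^2+W\psi^2),\qquad I_{2k+1}=\int D^{1/2}\Theta_k^2,\qquad I_{2k+2}=\int\Theta_k^2,\qquad \mathfrak b=\sum_{i\le J+1}\psi_i(\tau,\delta)^2.$$

**Lemma 10.** *For $1\le n\le2j_*+2$,*

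$$\frac{dI_n}{d\tau}+c\,I_{n-1}\lesssim\mathfrak b,\qquad\text{where }c>0\text{ and }c^{-1}\lesssim1.$$

*Proof.* Let $a\in\{0,\frac12\}$. Since $D^a$ is nondecreasing, integration by parts gives

$$\int D^au^2\le2\delta\,(D^au^2)(\delta)+4\int\sigma^2D^a(u')^2.$$

Apply this to $\psi_0,\dots,\psi_k$. For $\delta$ small we obtain

$$\sum_{i\le k}\int D^a\psi_i^2\le C\int\sigma^2D^a\Theta_k^2+C\mathfrak b. \tag{7.8}$$

Multiply (7.7) by $D^a\Theta_k$:

$$\begin{aligned}&T(D^a\Theta_k^2)+\tfrac12(D^{a+1}\Theta_k^2)'+\big(k+\tfrac{1-a}2\big)D'D^a\Theta_k^2\\&\qquad=\tfrac{w_k}2(D^a\psi_k^2)'-\tfrac{w_k}2(D^a)'\psi_k^2+w_kD^a\psi_k\sum_ia_{ki}\psi_i+D^a\Theta_k\mathcal E_k.\end{aligned}$$

Integrate in $\sigma$. The second term on the left contributes a nonnegative amount, and the coefficient of the third is at least $\frac14$.

On the right, the first term contributes at most $\frac12w_k\mathfrak b$, and the second is nonpositive. The last two contribute at most $\frac1{16}\int D'D^a\Theta_k^2$ plus a quantity $\lesssim\sum_{i\le k}\int D^a\psi_i^2$. By (7.8) and $\sigma^2\le C\delta D'$, that quantity is absorbed for small $\delta$, up to $\mathfrak b$. Hence

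$$\frac d{d\tau}\int D^a\Theta_k^2+\frac18\int D'D^a\Theta_k^2\lesssim\mathfrak b.$$

For $a=0$, the bulk term controls $I_{2k+1}$ by (7.3). For $a=\frac12$, it controls $\int D\Theta_k^2$, and hence $\int\sigma^2\Theta_k^2$. By (7.8) with $a=0$, it therefore controls $I_{2k}$ up to $\mathfrak b$. ∎

Suppose that $\int_1^\infty\tau^P\mathfrak b\,d\tau=O(1)$. Multiply Lemma 10, at level $n-p$, by $\tau^p$ and induct on $p$. For $1\le n\le2j_*+2$ this gives

$$\sup_\tau\tau^pI_{n-p}+\int_1^\infty\tau^pI_{n-p-1}\,d\tau=O(1),\qquad 0\le p\le\min(P,n-1). \tag{7.9}$$

### 7.4. Decay of the energy

We claim that every solution satisfies

$$\int_1^\infty\tau^PB[\psi]\,d\tau=O(1)\qquad(0\le P\le2J+2). \tag{7.10}$$

For $P=0$ this follows from Lemma 9. Assume it for some $P\le2J+1$.

By (7.6), $\int\tau^P\mathfrak b\,d\tau=O(1)$ at both ends. Apply (7.9) with $n=P+1$ and $p=P$, which is allowed since $j\ge J$. This gives $\int\tau^PI_0\,d\tau=O(1)$ at both ends. The rest of $E$ is $\lesssim B[\psi]+B[T\psi]$. Therefore

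$$\int_1^\infty\tau^PE\,d\tau=O(1). \tag{7.11}$$

Multiply the estimate of Lemma 9 by $\tau^P$ and integrate. Together with (7.11), this gives (7.10) for $P+1$, and the claim follows.

Since $E$ is nonincreasing, (7.11) with $P=2J+1$ gives $E=O(\tau^{-2J-2})$. By (7.6),

$$\partial_y^i\psi=O(\tau^{-J-1})\quad\text{for }\delta\le y\le1-\delta,\ i\le J+1,\qquad \mathfrak b=O(\tau^{-2J-2}). \tag{7.12}$$

### 7.5. Proof of Theorem 8

It remains to treat $\sigma\le\delta$ at each end.

*Case $j\ge J+1$.* Apply (7.9) with $n=2J+4$ and $P=2J+2$. This gives

$$I_{2k+2}=O(\tau^{2(k-J-1)})\qquad(0\le k\le J+1).$$

By (7.8) and (7.12), $\|\psi_{k+1}\|_{L^2}=O(\tau^{k-J-1})$. Integrating from $\sigma=\delta$ gives $\psi_k=O(\tau^{k-J-1})$.

In particular $\|\psi_1\|_{L^2}$ and $\|T\psi_1\|_{L^2}$ are $O(\tau^{-J-1})$. By (7.2), so is $\|D\psi_2\|_{L^2}$. Since $\sigma^2\le CD$,

$$\sigma^2\psi_1^2=\int_0^\sigma\big(2\sigma\psi_1^2+2\sigma^2\psi_1\psi_2\big)=O(\tau^{-2J-2}).$$

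*Case $j=J$.* Now $w_J=0$, so $\Theta=\Theta_J$ satisfies the transport equation $Z_J\Theta=\mathcal E_J$. We compare it with a barrier. By (7.3), there is an absolute $c_0>0$ with $4c_0\sqrt D\le D'$. Put

$$\eta=c_0\tau\sqrt D,\qquad \Gamma=(1+\eta)^{-J-2}+\sqrt D\,(1+\eta)^{-J-1}.$$

Then

$$(2T+D\partial_\sigma)\eta=2c_0\sqrt D+\tfrac12D'\eta\le\tfrac12D'(1+\eta),\qquad (2T+D\partial_\sigma)\sqrt D\ge0.$$

It follows that

$$Z_J\Gamma\ge\big(J+1-\tfrac{J+2}2\big)D'\Gamma\ge\tfrac12D'\Gamma. \tag{7.13}$$

Treating $\eta\le1$ and $\eta\ge1$ separately, we also find

$$\Gamma\asymp(1+\eta)^{-J-2}+\tau^{-1}(1+\eta)^{-J}. \tag{7.14}$$

The right side is decreasing in $\sigma$ and is at least $c\,\tau^{-J-1}$.

Let $A$ be the supremum of $|\Theta|/\Gamma$ on $[1,\tau_1]\times[0,\delta]$. Regard the definition of $\Theta$ as an ordinary differential equation in $\sigma$, and integrate from $\sigma=\delta$. Grönwall's inequality, (7.12) and (7.14) give

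$$\sum_{i\le J}|\psi_i|\le C\sqrt{\mathfrak b}+C\int_\sigma^\delta|\Theta|\le\big(O(1)+C\delta A\big)\Gamma.$$

By (7.13), $|Z_J\Theta|\le\big(O(1)+C'\delta A\big)Z_J\Gamma$, where $C'\lesssim1$ is independent of $\delta$.

The characteristics of $Z_J$ satisfy $d\sigma/d\tau=D/2\ge0$. Followed backwards, they stay in $[0,\delta]$ and reach $\tau=1$, where $\Gamma\asymp1$. Comparison along them gives $A\le O(1)+C'\delta A$. For small $\delta$ we conclude that $A=O(1)$, independently of $\tau_1$. Since $\eta\ge c\tau\sigma$,

$$\psi_{J+1}=O\big((1+\tau\sigma)^{-J-2}+\tau^{-1}(1+\tau\sigma)^{-J}\big).$$

For $i\le J$, Taylor's formula at $\sigma=\delta$ gives

$$|\psi_i|\le O(\tau^{-J-1})+\int_0^\delta\sigma^{J-i}|\psi_{J+1}|\,d\sigma.$$

The integrand is $O\big(\tau^{i-J}[(1+\tau\sigma)^{-2}+\tau^{-1}]\big)$, so $\psi_i=O(\tau^{i-J-1})$. The same formula bounds $\sigma|\psi_1|$ by $O(\tau^{-J-1})$ plus the integral with $i=0$. ∎

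## 8. Proof of Theorems 1 and 2

Apply Propositions 4, 5 and 6 to each mode. For $\ell\ge2$, all the gauge vectors are differential expressions in the mode coefficients, with coefficients growing at most polynomially in $\ell$. Their sum therefore converges to a smooth vector field on $\mathcal R$. The remainder $(\hat h,\hat F)$ is the sum of the terms (5.1) and (6.1).

By Lemma 7(c), every master quantity has $j\ge1$ at both ends. Thus Theorem 8 applies with $J=1$, uniformly in $Q$. If $\ell\ge J+1$, it applies with that $J$, again uniformly in $Q$. If $|Q|<1$, the last assertion of Lemma 7 shows that $\ell\ge J$ suffices.

Apply Theorem 8 to $T^n\psi$ and use (2.2). For $i,n\le J+1$,

$$\partial_r^iT^n\psi=O(\tau^{i-J-1}),\qquad r\,LT^n\psi=O(\tau^{-J-1}).$$

Derivatives of $L\psi$ in $r$ are given by the equation itself, since $\partial_rL\psi=r^{-2}W\psi$ by (2.1).

Each term of $\hat h$ in (5.1) and (6.1) has the form

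$$r^{-1}\psi\,\mathsf A+(L\psi)\,\mathsf B.$$

Here $\mathsf A,\mathsf B$ are stationary tensors whose norms $|\cdot|_k$ are bounded by a power of $\ell$, uniformly in $r\ge1$ and $Q$. Hence each mode satisfies

$$|\hat h|_k=O(r^{-1}\tau^{k-J-1})\qquad(k\le J+1).$$

Similarly, $|d(\psi X)|_k=O(r^{-1}\tau^{k-J})$ for $k\le J$. This bounds $\hat F$ in the co-closed case. In the closed case, linearizing $F=-{*G}$ expresses $\hat F$ as $-{*\hat G}$ plus a contraction of $\hat h$ with $G$, so the same bound holds. Summing over the modes proves Theorem 1 and (1.2).

For a vacuum perturbation of Schwarzschild we have $Q=0$ and $\dot F=0$. The master quantities with $\ell=1$ then vanish, so we may take $J=2$. ∎

## 9. Proof of Theorem 3

Take $|Q|=1$, $\ell=2$, $s=2$ and co-closed parity. Then $e_1e_2\ne0$, and $j=1$ at the horizon.

Solve (3.5) with smooth characteristic data supported in $1\le r\le\frac32$ on $\{v=1\}$, and zero data on the outgoing ray from $(v,r)=(1,2)$. Choose the data so that $\theta_0:=\Theta_1(1,0)\ne0$. By Proposition 5, this gives a regular solution that vanishes on $\Sigma_1\cap\{r\ge2\}$. Constants below may depend on this solution.

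By Theorem 8, $|\psi|+|\psi_1|\le C\tau^{-1}$ and $|\Theta_1|\le C$. Since $D'\le C\sigma$, equation (7.7) gives

$$|(2T+D\partial_\sigma)\Theta_1|\le C\sigma.$$

Along backward characteristics $\sigma$ does not increase, so $|\Theta_1(\tau,\sigma)-\theta_0|\le C\tau\sigma$. Therefore $\varphi=e_1r\psi$ satisfies

$$|\partial_r^2\varphi-e_1\theta_0|\le C\big(\tau(r-1)+\tau^{-1}\big).$$

Fix a small $\varepsilon>0$. For large $\tau$, the function $\partial_r^2\varphi$ has constant sign and modulus at least $\frac12|e_1\theta_0|$ on the segment $S_\tau=\Sigma_\tau\cap\{r\le1+\varepsilon/\tau\}$. Taking second and first differences along $S_\tau$, we obtain

$$\operatorname{osc}_{S_\tau}\varphi\ge c\tau^{-2},\qquad \sup_{S_\tau}|\partial_r\varphi|\ge c\tau^{-1},\qquad \sup_{S_\tau}|\partial_r^2\varphi|\ge c. \tag{9.1}$$

Now let $(h',\dot F')$ be as in the theorem. Write the projection of $h'$ onto this mode as $2\mathfrak h\cdot X+h_2\hat X$. Linearized Kerr–Newman solutions do not contribute to it. By (4.4), the one-form $\mathfrak h-r^2d(r^{-2}h_2)$ is gauge invariant, so it equals $\star d\varphi$. Its $r$-component gives

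$$\partial_r(\varphi-h_2)=-\mathfrak h_r-2h_2/r.$$

The three quantities in (9.1) are therefore bounded by $C\sup_{S_\tau}|h'|_k$ with $k=0,1,2$, respectively. This proves the lower bounds for $h'$.

The corresponding projection of $\dot F'$ is the gauge-invariant form $-e_2\,d(\psi X)$. It controls $\partial_r\psi$, and its first derivatives control $\partial_r^2\psi$. Since $|\psi|\le C\tau^{-2}$ and $|\partial_r\psi|\le C\tau^{-1}$, the last two bounds in (9.1) also hold with $\psi$ in place of $\varphi$. This proves the lower bounds for $\dot F'$. ∎
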